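\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}\newcommand{\TT}{\mathbb T}
\newcommand{\F}{\mathcal F}\newcommand{\LL}{\mathcal L}\newcommand{\JJ}{\mathcal J}
\newcommand{\Alg}{\mathfrak A}\newcommand{\hh}{\mathfrak h}\newcommand{\kk}{\mathfrak k}
\newcommand{\eff}{\mathrm{eff}}\newcommand{\TB}{\mathrm{TB}}
\newcommand{\dG}{\mathrm d\Gamma}
\DeclareMathOperator{\Ran}{Ran}\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\sgn}{sgn}

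\title{Exact Tight-Binding Reduction and Topological Equivalence\\ for Interacting Electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Correlated and topological phases of electrons in crystals are studied mostly through lattice
models, such as the Hubbard model. For independent electrons in deep wells and a strong magnetic
field, Shapiro and Weinstein proved that the lattice and continuum descriptions have the same
topological indices. For interacting electrons at positive density, the known ways of eliminating
the higher bands leave an error proportional to the volume. Such an error cannot resolve a gap,
a degeneracy or a Hall conductance.

We prove a reduction with no error. Consider continuum electrons with a smooth finite-range pair
interaction and no ultraviolet cutoff. The interaction is small relative to the band gap, but
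may be large relative to the band width. We construct a quasi-local lattice Hamiltonian which
is unitarily equivalent to the continuum Hamiltonian in a fixed energy window above the ground
state, uniformly in the volume. No many-body gap, translation invariance or condition on the
filling is assumed. In the strong-binding limit this lattice Hamiltonian converges to the
Hubbard--Hofstadter model. The continuum system and its exact lattice model have the same
low-lying gaps, ground-state degeneracy and Hall conductance, integer or fractional.
\end{abstract}

\tableofcontents

\section{Introduction}

Since the work of Hubbard \cite{Hub}, interacting electrons in a narrow band have been modelled
by keeping one orbital per atom and discarding all others. The mathematical theory of the
interacting quantum Hall effect is likewise largely a lattice theory \cite{HM,GMP,BBDF,MMMTW}.
The electrons themselves obey a many-body Schr\"odinger equation in the continuum, so one would
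like to know whether anything is lost on the way to the lattice.

For one electron the answer is known. Tight-binding limits were established in \cite{FLW}
and, in strong magnetic fields, by Shapiro and Weinstein \cite{SW}, using the hopping estimates
of \cite{FSW}. In \cite{SW} the limit holds in the norm resolvent sense and preserves the
topological indices. Here we answer the question for interacting electrons at positive density.

\subsection{The continuum many-electron Hamiltonian}

Let $h$ be the magnetic Schr\"odinger operator of a two-dimensional crystal on a torus of
side $L$. We study
\begin{equation}\label{H}
H=\sum_j(h_j-\mu)+g\sum_{i<j}w(x_i-x_j)
\end{equation}
on the Fock space of spin-$\frac12$ fermions. The lowest band of $h$ is narrow, lies near zero,
and is separated from the rest of the spectrum by a gap of size about $\gamma$. In the crystal
of \cite{SW} its width is of the order of the hopping coefficient $\rho^\lambda$, which is
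exponentially small in the field strength $\lambda$. The electrons are strongly correlated
when $|g|\gtrsim|\rho^\lambda|$.

\subsection{Main results}

\subsubsection{An exact lattice model: Theorems \ref{main} and \ref{hubbard}}
Let $E_0$ be the ground-state energy of $H$. We construct a lattice Hamiltonian $H^\eff$, with
one orbital per atom, and a map $\JJ$ between the two Fock spaces such that
\[
H^\eff\JJ=\JJ H\qquad\text{on all states of energy at most }E_0+\gamma/8 .
\]
The map $\JJ$ is unitary between the low-energy subspaces, so no eigenvalue is gained or lost.
The terms of $H^\eff$ decay as any prescribed power of their range, and all constants are
independent of $L$. For the crystal of \cite{SW} and $g$ of order $|\rho^\lambda|$, the
operator $H^\eff/|\rho^\lambda|$ converges to the Hubbard--Hofstadter model.

\subsubsection{Topological equivalence: Theorem \ref{topology}}
The construction is continuous in the boundary twists. Hence $H$ and $H^\eff$ have isomorphic
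ground-state bundles whenever either has one. If the limiting lattice model is stably gapped,
then the continuum system is gapped, with the same degeneracy and Hall conductance.

\subsection{Discussion of Theorem \ref{main}}

The Schur complement used in \cite{SW} does not extend to positive density. The coupling between
bands has norm growing with $L$, and a typical ground state has a positive density of
electrons outside the lowest band. The usual remedy is a local Schrieffer--Wolff transformation
\cite{ScW}. Its rigorous versions \cite{DFFR,BDL,ADHH}, which are the closest predecessors of
this paper, concern bounded lattice Hamiltonians and stop at a finite order. They leave a
remainder that is small per site but extensive. Convergent schemes, including ones for unbounded
interactions, are known when the low-energy space is a single gapped ground state \cite{Y,DFP}
or a topologically degenerate one \cite{BHM}. Here the effective model may be gapless.

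There is a reason to expect the Schrieffer--Wolff series to diverge: many excitations within
the band can together pay for one excitation out of it. We therefore do not block-diagonalize
$H$. We ask only for a quasi-local unitary that moves the \emph{low-energy states} into the
lowest band. This takes two steps.
\begin{enumerate}
\item On low-energy states, the energy $H_z$ stored in the higher bands near a point $z$
\emph{equals} a small quasi-local operator $B_z$.
\item Any subspace obeying such constraints can be rotated exactly into the common kernel of
the $H_z$. This step uses only that the $H_z$ commute, so it meets no resonances.
\end{enumerate}
Compressing the rotated Hamiltonian to that kernel gives $H^\eff$.

The first step uses spectral filtering, as in \cite{HW} and in the energy-lowering operators
of \cite{DCL}. Filtering is local only in the presence of a Lieb--Robinson bound \cite{LR}.
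In the continuum, such bounds in operator norm are available for regularized interactions
\cite{GNRS,HLS}; see \cite{DN} for a recent account. We avoid needing one for $H$. We add to $H$
a nonnegative operator that vanishes on the low-energy states and cancels the unbounded
couplings. This operator is built from the constraints themselves, and an induction on their
range closes the argument. The second step is a Newton iteration of local unitaries in the
spirit of \cite{BHM,DFP}, applied to constraints instead of a Hamiltonian.

\subsection{Outline and further directions}
Section \ref{framework} fixes the setting and Section \ref{theorems} states the results.
Section \ref{outline} reduces Theorem \ref{main} to three propositions, proved in Sections
\ref{energy} and \ref{newton} and Appendix \ref{lifting}. Section \ref{topproof} treats
topological equivalence, and Appendix \ref{limit} identifies the limiting model.

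Three questions remain open here. We need $w$ smooth and of finite range, which excludes the
Coulomb potential. We obtain any fixed power of decay, but not all powers for a single $H^\eff$.
Finally, we do not decide which lattice models are stably gapped; that is a hypothesis in
Theorem \ref{topology}(b) and is used nowhere else.

\subsection{Notation and conventions}
$\F(\kk)$ is the fermionic Fock space over $\kk$, and $\Gamma,\dG$ denote second quantization.
All many-body operators conserve the particle number. If $\kk=\bigoplus_z\kk_z$, an operator is
\emph{localized in $X$} if it acts only on the first factor of
$\F(\kk)\cong\F(\kk_X)\otimes\F(\kk_{X^c})$. Operators localized in disjoint sets commute.
The bounded operators localized in $X$ form the algebra $\Alg(X)$. For a self-adjoint $\Phi$ put
\[
\|\Phi\|_\nu=\inf\Big\{\sup_z\sum_{X\ni z}(1+\diam X)^\nu\|\Phi_X\|\ :\
\Phi=\sum_X\Phi_X,\ \Phi_X\in\Alg(X)\Big\}.
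\]
Constants, including those implicit in $\lesssim$, never depend on the volume.

\section{Mathematical framework}\label{framework}

\subsection{The one-electron Hamiltonian}
Let $\lambda\ge2$, $\lambda L^2\in2\pi\ZZ$ and $\TT_L=\RR^2/(L\ZZ)^2$. Put
\[
h=(-i\nabla-\lambda Ax)^2+\mathcal V(x),\qquad Ax=\tfrac12e_3\wedge x,
\]
with $\mathcal V$ real on $\TT_L$. As boundary condition, the magnetic translation by $Le_j$
acts as $e^{i\theta_j}$, where $\theta\in(\RR/2\pi\ZZ)^2$. The operator acts on
$\hh=L^2([0,L)^2)\otimes\CC^2$, trivially on spin. We fix an even real
$w\in C_c^\infty(\RR^2)$, periodize it, and define $H$ on $\F(\hh)$ by \eqref{H}.

\begin{assumption}\label{band}
For fixed constants $a,\gamma,C_\alpha>0$ and a parameter $\tau>0$:
\begin{enumerate}
\item[(h1)] $|\partial^\alpha\mathcal V|\le C_\alpha\lambda^2$ for all $\alpha$.
\item[(h2)] There are a set $\GG\subset\TT_L$ with minimal spacing at least $a$ and
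orthonormal functions $(u_n)_{n\in\GG}$ whose span is invariant under $h$. On its orthogonal
complement, $h\ge\gamma$.
\item[(h3)] $\|e^{|x-n|/\lambda^3}u_n\|\le\lambda$ and
$|\langle u_n,hu_m\rangle|\le\tau e^{-|n-m|/\lambda^3}$. Moreover $|g|,|\mu|\le\tau$.
\end{enumerate}
\end{assumption}
The exponent $3$ is only a convenient choice. Neither $\mathcal V$ nor $\GG$ need have any
symmetry. Let $P$ project onto the span of the $u_n$, with both spins. We identify
$\F(P\hh)$ with the lattice Fock space $\F_\GG=\F(\ell^2(\GG)\otimes\CC^2)$ and write
$c_{n\sigma}$ for the annihilation operators. These also act on $\F(\hh)$, so lattice
observables are continuum observables. Let $H^P$ be the compression of $H$ to $\F_\GG$.

\subsection{The strong-binding crystal}\label{crystal}
Our main example is the crystal of \cite{SW} on the square lattice $(a\ZZ)^2$:
\[
\mathcal V(x)=\lambda^2\sum_{n\in(a\ZZ)^2}v_0(x-n)-e_0^\lambda .
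\]
Here $v_0\le0$ is radial, smooth and compactly supported, with a unique minimum at $0$, and
$(e^\lambda_0,\varphi_0)$ is the ground-state eigenpair of one atom. As in \cite{SW}, we assume
that $\varphi_0$ is radial, that the atomic gap is bounded below as $\lambda\to\infty$, and that
$a$ is large enough. Let $\rho^\lambda\in\RR$ be the nearest-neighbor hopping coefficient of
\cite{SW,FSW}. It is nonzero for large $\lambda$, hence of constant sign.

Fix $\lambda_0$ with $\lambda_0a^2/2\pi$ rational, and let $\lambda$ run through
$\lambda_0+4\pi a^{-2}\mathbb N$. Then the Harper operator
$h^\TB_{nm}=e^{i\lambda n\wedge m/2}\delta_{|n-m|,a}$ does not depend on $\lambda$. Take
$L\in a\mathbb N$ with $\lambda_0L^2\in2\pi\ZZ$, and let $h^\TB(\theta)$ be this operator with
the boundary conditions above. For $g_0,\mu_0\in\RR$ the \emph{Hubbard--Hofstadter model} is
\begin{align*}
H^\TB(\theta)={}&\sgn\rho^\lambda\sum_{n,m,\sigma}h^\TB_{nm}(\theta)\,c^*_{n\sigma}c_{m\sigma}
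+g_0w(0)\sum_nN_{n\uparrow}N_{n\downarrow}\\
&+\frac{g_0}2\sum_{n\ne m}w(n-m)N_nN_m-\mu_0\sum_nN_n,
\end{align*}
where $N_{n\sigma}=c^*_{n\sigma}c_{n\sigma}$ and $N_n=N_{n\uparrow}+N_{n\downarrow}$.

\section{Main theorems}\label{theorems}

\begin{thm}[Exact tight-binding reduction]\label{main}
For every $\nu\in\mathbb N$ there is $\kappa$, depending only on $\nu,a,\gamma,(C_\alpha)$ and
$w$, with the following property. Let Assumption \ref{band} hold with $\tau\le\lambda^{-\kappa}$
and $L\ge\lambda^\kappa$, and let $E_0=\inf\sigma(H)$. Then there are a self-adjoint $H^\eff$
on $\F_\GG$ and a contraction $\JJ:\F(\hh)\to\F_\GG$, both conserving particle number, such that:
\begin{enumerate}
\item[(a)] $\JJ$ maps $\Ran\mathbf 1(H\le E_0+\gamma/8)$ unitarily onto
$\Ran\mathbf 1(H^\eff\le E_0+\gamma/8)$, and $H^\eff\JJ=\JJ H$ on the former space.
\item[(b)] $\|H^\eff-H^P\|_\nu\le\lambda^\kappa\tau^2$.
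\item[(c)] For each lattice observable $O$ localized in $X\subset\GG$ there is $O^\eff$ with
$\langle\Psi,O\Psi'\rangle=\langle\JJ\Psi,O^\eff\JJ\Psi'\rangle$ for all $\Psi,\Psi'$ in that
space. It satisfies $\|O^\eff-O\|\le\lambda^\kappa\tau|X|\|O\|$, and it lies within
$\lambda^\kappa\tau|X|\|O\|(1+r)^{-\nu}$ of an operator localized in the $r$-neighborhood of $X$.
\item[(d)] If the assumption holds for all $\theta$, with $u_n$ continuous in $\theta$, then
$H^\eff$ and $\JJ$ can be chosen continuous in $\theta\in(\RR/2\pi\ZZ)^2$.
\end{enumerate}
\end{thm}

\begin{thm}[Emergence of the Hubbard--Hofstadter model]\label{hubbard}
Consider the crystal of Section \ref{crystal} with $g=g_0|\rho^\lambda|$ and
$\mu=\mu_0|\rho^\lambda|$, for any fixed $g_0,\mu_0\in\RR$ and $\nu$. For large $\lambda$ all
parts of Theorem \ref{main} apply, and
\[
\lim_{\lambda\to\infty}\ \sup_{L\ge\lambda^\kappa}\ \sup_\theta\
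\big\||\rho^\lambda|^{-1}H^\eff(\theta)-H^\TB(\theta)\big\|_\nu=0 .
\]
\end{thm}
In units of the hopping, the window in which the reduction is exact is exponentially large
in $\lambda$.

\subsection{Application to topological equivalence}
Let $\mathcal E_1\le\mathcal E_2\le\cdots$ be the eigenvalues of a family of Hamiltonians
indexed by $\theta$. If $\mathcal E_d(\theta)<\mathcal E_{d+1}(\theta)$ for all $\theta$, the
first $d$ eigenvectors span a vector bundle over the torus of twists. Its Chern number
$\mathrm{Ch}$ gives the twist-averaged Hall conductance
$\sigma_{\rm Hall}=\mathrm{Ch}/(2\pi d)$ \cite{NTW,AS}.

\begin{defn}
$H^\TB$ is \emph{stably gapped with multiplicity $d$} if there are $\nu$ and
$\varepsilon_1,\Delta>0$ such that, for all large $L$, all $\theta$ and all $\Phi$ with
$\|\Phi\|_\nu\le\varepsilon_1$, the eigenvalues of $H^\TB(\theta)+\Phi$ satisfy
$\mathcal E_d-\mathcal E_1\le1$ and $\mathcal E_{d+1}-\mathcal E_d\ge\Delta$.
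\end{defn}

\begin{thm}[Topological equivalence]\label{topology}
\begin{enumerate}
\item[(a)] In the setting of Theorem \ref{main}(d), suppose that one of $H$ and $H^\eff$
satisfies $\mathcal E_d<\min(\mathcal E_{d+1},\mathcal E_1+\gamma/8)$ for all $\theta$. Then so
does the other, the two bundles are isomorphic, and the Hall conductances agree.
\item[(b)] In the setting of Theorem \ref{hubbard}, suppose that $H^\TB$ is stably gapped with
multiplicity $d$. Then for large $\lambda$, all $L\ge\lambda^\kappa$ and all $\theta$, the
continuum Hamiltonian satisfies $\mathcal E_{d+1}-\mathcal E_d\ge\Delta|\rho^\lambda|$, and
$\sigma_{\rm Hall}(H)=\sigma_{\rm Hall}(H^\TB)$.
\end{enumerate}
\end{thm}

\section{Detailed outline of the proof of Theorem \ref{main}}\label{outline}

\subsection{An exact Schrieffer--Wolff theorem}
Fix $\nu$ and put $q=2\nu+32$, $p=4q+6$. Let $\Lambda$ be a finite two-dimensional discrete
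torus with the sup-distance, and let $\Lambda_r(z)$ be the ball of radius $r$ about $z$. Each
site carries a Fock space $\F(\kk_z)$, possibly of infinite dimension. It also carries a
self-adjoint $H_z$ with spectrum in $\{0\}\cup[1,\infty)$ that annihilates the vacuum. Write
\[
H_X=\sum_{z\in X}H_z,\qquad\Pi_X=\mathbf 1(H_X=0),\qquad Q_X=1-\Pi_X,\qquad\Pi=\Pi_\Lambda .
\]
Inverses such as $H_X^{-1}$ are taken on $\Ran Q_X$ and extended by zero.

For $|X|\le4$ let $V_X$ be symmetric on $\Dom H_X$ and localized in $X$. Suppose that
\begin{equation}\label{V}
\|(1+H_X)^sV_X(1+H_X)^{-s-1}\|\le\varepsilon_X\ \ (s=0,p),\qquad
\|(1+H_X)^pV_X\Pi_X\|\le\eta_X\le\varepsilon_X,
\end{equation}
\begin{equation}\label{sum}
\sup_z\sum_{X\ni z}(1+\diam X)^{10q}\varepsilon_X\le\varepsilon,\qquad
\sup_z\sum_{X\ni z}(1+\diam X)^{10q}\eta_X\le\eta\le\varepsilon .
\end{equation}
We use the standard fact that if $T$ is symmetric, $\Theta\ge0$ and
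$\|T\psi\|\le\|\Theta\psi\|$ on $\Dom\Theta$, then $\pm T\le\Theta$. Thus for
$\varepsilon<1$ the form sum
\[
\mathsf H=H_\Lambda+\sum_XV_X
\]
is self-adjoint. Let $E_0=\inf\sigma(\mathsf H)$ and
$\LL=\Ran\mathbf 1(\mathsf H\le E_0+\frac12)$. We assume, without any quantitative bound, that
$\LL$ is finite-dimensional and contained in $\Dom H_\Lambda^p$. In this subsection and in
Sections \ref{energy}--\ref{newton}, constants depend only on $\nu$.

\begin{thm}\label{abstract}
If $\varepsilon\le\varepsilon_0(\nu)$, there is a unitary $U$ preserving $\Dom H_\Lambda$ such that
\[
U^*\LL\subset\Ran\Pi,\qquad\|\Pi U^*\mathsf HU\Pi-\Pi\mathsf H\Pi\|_\nu\lesssim\eta^2,
\]
the norm being that of an interaction on $\Ran\Pi=\bigotimes_z\ker H_z$. For $O\in\Alg(X)$ one
has $\|U^*OU-O\|\lesssim\eta|X|\|O\|$, and $U^*OU$ lies within $C\eta|X|\|O\|(1+r)^{-\nu}$ of an
operator localized in the $r$-neighborhood of $X$.
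\end{thm}

For $1\le R\le\infty$ we measure locality about $z$ by
\[
\|O\|_{z,R}=\max\Big(\|O\|,\ \sup_{r\ge0}\,(1+r/R)^q\dist\big(O,\Alg(\Lambda_r(z))\big)\Big).
\]
Directly from the definition,
\begin{equation}\label{norms}
\|OO'\|_{z,R}\lesssim\|O\|_{z,R}\|O'\|+\|O\|\|O'\|_{z,R},\qquad
\|O\|_{z,R}\le(1+|y-z|)^q\|O\|_{y,R}.
\end{equation}
The norm is weak-$*$ lower semicontinuous, so it may be taken inside weak integrals.

\begin{prop}[Local constraints]\label{constraints}
If $\varepsilon$ is small, there are bounded $B_z$ with $\|B_z\|_{z,1}\lesssim\eta$ and
$H_z\Psi=B_z\Psi$ for all $\Psi\in\LL$ and $z\in\Lambda$.
\end{prop}

A \emph{circuit at scale $\ell$} is a product of boundedly many layers of gates $e^S$,
$S^*=-S$. The gates in a layer have disjoint supports of diameter $\lesssim\ell$, and every ball
of radius $\ell$ meets boundedly many gates. The circuit has \emph{size} $\sigma$ if each $S$
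preserves $\Dom H_\Lambda$ and $\|S\|+\sup_y\|[H_y,S]\|\le\sigma$.

\begin{prop}[Disentangling]\label{disentangle}
Let $\LL'\subset\Dom H_\Lambda$ be any subspace on which $H_z=B_z$ for all $z$, where
$\|B_z\|_{z,1}\le\eta'$ and $\eta'$ is small. Then there are circuits $\mathsf u_j$ at the scales
$\ell_j=\ell_0^{(3/2)^j}$, of size $\lesssim\eta'\ell_j^{2-q/2}$, such that
$U=\lim_j\mathsf u_0\cdots\mathsf u_j$ satisfies $U^*\LL'\subset\Ran\Pi$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{abstract}]
Apply the two propositions. Put $U_j=\mathsf u_0\cdots\mathsf u_{j-1}$ and
$\sigma_j=\eta\ell_j^{-\nu-14}$. If $O\in\Alg(X)$, only $C|X|$ gates of $\mathsf u_j$ act on
$O_j=U_j^*OU_j$. Hence $O_{j+1}-O_j$ is localized within $C\ell_j$ of $X$ and has norm
$\lesssim|X|\sigma_j\|O\|$. This proves the last assertion.

For $|X|\le4$, the identity $e^{-S}H_Xe^S=H_X+\int_0^1e^{-tS}[H_X,S]e^{tS}dt$ gives in the same
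way $U_j^*H_XU_j=H_X+G_j$. Here $G_0=0$, $G_{j+1}$ is localized within $C\ell_j$ of $X$, and
$\|G_{j+1}-G_j\|\lesssim\sigma_j$. So $\|G_j\|\lesssim\eta$, and $U$ preserves $\Dom H_\Lambda$.

Split
\begin{equation}\label{split}
V_X=K_X+V_X',\qquad K_X=Q_XV_XQ_X,\qquad V'_X=V_X\Pi_X+\Pi_XV_XQ_X,
\end{equation}
so that $\|V'_X\|\le2\eta_X$. The increments of $U_j^*V_X'U_j$ are $\lesssim\eta_X\sigma_j$.
Each of $K_X$ and $H_z$ has the form $H_XOH_X$, with $\|O\|\lesssim\varepsilon_X$ and
$\|O\|\le1$ respectively. Since $H_X\Pi=0$,
\[
\Pi U_j^*H_XOH_XU_j\Pi=\Pi G_jO_jG_j\Pi .
\]
This vanishes for $j=0$ and has increments $\lesssim\|O\|\eta\sigma_j$. By \eqref{sum}, all
increments together have $\|\cdot\|_\nu$-norm
$\lesssim\eta\sum_j\ell_j^{\nu+2}\sigma_j\lesssim\eta^2$.
\end{proof}

\subsection{From the continuum to Theorem \ref{abstract}}
The kinetic energy is not a sum of on-site terms. It becomes nearly so on large cells, after
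adding orbitals that low-energy states leave empty.

\begin{prop}\label{lift}
Under the hypotheses of Theorem \ref{main}, with $\kappa$ large, $\TT_L$ can be divided into
square cells $z\in\Lambda$ of side at most $\lambda^C$, with $C$ independent of $\kappa$, so that
the following holds. There are spaces
$\kk_z=(\ell^2(\GG\cap\mathrm{cell}_z)\otimes\CC^2)\oplus\kk'_z$, an isometry
$I:\hh\to\bigoplus_z\kk_z$ with $Iu_n=\delta_n$, and an operator $\mathsf H$ satisfying the
hypotheses of Theorem \ref{abstract} with $\eta\le\lambda^C\tau$. Moreover $\Ran\Pi=\F_\GG$, and
on $\F(I\hh)\otimes\F((I\hh)^\perp)$
\begin{equation}\label{decouple}
\tfrac\gamma2\,\mathsf H=H\otimes1+1\otimes\dG(h_{\rm aux}),\qquad h_{\rm aux}\ge\gamma/3 .
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}(a)--(c)]
By \eqref{decouple}, $\LL$ is the image under $\Gamma(I)$ of the spectral subspace of $H$ within
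$\gamma/4$ of its ground-state energy. With $U$ from Theorem \ref{abstract}, define
\begin{equation}\label{defs}
H^\eff=\tfrac\gamma2\,\Pi U^*\mathsf HU\Pi,\qquad\JJ=\Pi U^*\Gamma(I),\qquad
O^\eff=\Pi U^*OU\Pi .
\end{equation}
Thus $H^\eff$ is unitarily equivalent to the compression of $\frac\gamma2\mathsf H$ to the
finite-dimensional space $\Ran U\Pi$, which contains $\LL$. Since $\LL$ reduces $\mathsf H$, it
reduces the compression. On its orthogonal complement in $\Ran U\Pi$ the quadratic form lies
strictly above the window defining $\LL$. This proves (a). Since
$\frac\gamma2\Pi\mathsf H\Pi=H^P$, parts (b) and (c) follow from Theorem \ref{abstract}.
Passing from cell distances to physical distances costs a factor $\lambda^{C\nu}$.
\end{proof}

\section{Energy estimates and the proof of Proposition \ref{constraints}}\label{energy}

Write $O\equiv O'$ if $O=O'$ on $\LL$, and let $[O]_{z,R}$ be the infimum of $\|B\|_{z,R}$ over
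bounded $B\equiv O$. For $k\ge0$ put $Q_{z,k}=\mathbf 1(2^k\le H_z<2^{k+1})$ and
\[
\beta(R)=\sup_{z,k}\,2^{pk}\,[Q_{z,k}]_{z,R}.
\]
This is finite, since $\Lambda$ is finite and $H_\Lambda^p$ is bounded on $\LL$. We shall prove
$\beta(1)\lesssim\eta$. The proposition then follows with $B_z=\sum_kH_zQ_{z,k}B_{z,k}$, where
$B_{z,k}\equiv Q_{z,k}$ nearly attains the infimum.

Fix $R,z,k$. Put $M=2^k$, $\beta=\beta(R)$ and $d_X=1+\max_{y\in X}|y-z|$.

\subsection{Truncating the couplings}
For $N\ge1$ let
\[
\pi_N(E)=E\min(1,E/N)^p,\qquad\Theta_X^N=\sum_{y\in X}\pi_N(H_y),\qquad
e_X^N=\mathbf 1(H_X<N).
\]
With $K_X$ from \eqref{split}, we claim that
\begin{equation}\label{Kbound}
\|(1-e_X^N)K_X\psi\|+\|K_X(1-e^N_X)\psi\|\le C_1\varepsilon_X\|\Theta_X^N\psi\|.
\end{equation}
Indeed, $K_X=K_XQ_X$ and $1+H_X\le2H_X$ on $\Ran Q_X$. On the component $(1-e_X^N)\psi$ use
\eqref{V} with $s=0$. On the component $e^N_X\psi$ use $s=p$, which gains $N^{-p}$ from the
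projection on the left. This gives the bound $C\varepsilon_X\|\pi_N(H_X)\psi\|$, and
$\pi_N(H_X)\lesssim\Theta_X^N$ because $|X|\le4$.

Choose $B_{y,j}\equiv Q_{y,j}$ with $\|B_{y,j}\|_{y,R}\le2\beta2^{-pj}$, and set
\[
B_X^N=(\Theta_X^N)^{-1}\sum_{y\in X}\sum_{j\ge0}\pi_N(H_y)Q_{y,j}B_{y,j}.
\]
We have $\|(\Theta^N_X)^{-1}\pi_N(H_y)\|\le1$ and $\sum_j\pi_N(2^{j+1})2^{-pj}\lesssim N^{1-p}$.
Hence \eqref{norms} gives
\begin{equation}\label{BX}
B_X^N\equiv Q_X,\qquad\|B_X^N\|_{z,R}\lesssim\beta d_X^q,\qquad
\|\Theta_X^NB_X^N\|_{z,R}\lesssim\beta d_X^qN^{1-p}.
\end{equation}

We truncate each coupling at a height that grows with its distance from $z$:
\[
N_X=Md_X^{1/2},\qquad K_X^\flat=e_X^{N_X}K_Xe_X^{N_X},\qquad V_X^\flat=K_X^\flat+V'_X .
\]
Then $\|V_X^\flat\|\lesssim\varepsilon_XMd_X^{1/2}$.

Let $X\ni z$. Then $Q_{z,k}\le1-e_X^M$. By \eqref{Kbound}, both $Q_{z,k}K_X$ and
$Q_{z,k}K^\flat_X$ have the form $O\Theta_X^M$ with $O\in\Alg(X)$ and
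$\|O\|\lesssim\varepsilon_X$. Also $\|Q_{z,k}V'_X\|\le\eta_XM^{-p}$ by \eqref{V}. Since
$\Theta_X^M\equiv\Theta_X^MB_X^M$, \eqref{BX} and \eqref{sum} yield
\begin{equation}\label{source}
\sum_{X\ni z}\Big([Q_{z,k}V_X]_{z,R}+[Q_{z,k}V^\flat_X]_{z,R}\Big)
\lesssim(\eta+\varepsilon\beta)M^{1-p}.
\end{equation}

\subsection{A Hamiltonian with bounded couplings and the same low-energy states}
In this subsection we take $N=N_X$ and omit the superscript. By \eqref{Kbound},
\[
\Xi_X:=K_X^\flat-K_X+C_1\varepsilon_X\Theta_X\ge0,\qquad
\|\Xi_X\psi\|\le2C_1\varepsilon_X\|\Theta_X\psi\| .
\]
Define, on $\Dom H_\Lambda$,
\begin{equation}\label{flat}
\mathsf H^\flat=\mathsf H+\sum_X(Q_X-B_X)^*\,\Xi_X\,(Q_X-B_X).
\end{equation}
Then $\mathsf H^\flat\ge E_0$, and $\mathsf H^\flat\equiv\mathsf H$ by \eqref{BX}. Expanding the
product gives
\begin{equation}\label{flat2}
\mathsf H^\flat=\sum_yH^\flat_y+\sum_XV_X^\flat+Y,
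\end{equation}
where
\[
H_y^\flat=H_y+C_1\sum_{X\ni y}\varepsilon_X\pi_{N_X}(H_y),\qquad
Y=\sum_X\big(B_X^*\Xi_XB_X-\Xi_XB_X-(\Xi_XB_X)^*\big).
\]
Only the on-site terms in \eqref{flat2} are unbounded, so $\mathsf H^\flat$ is self-adjoint.
The operator $Y$ is not extensive. If $\beta\le1$, then by \eqref{BX}
\begin{equation}\label{Y}
\|Y\|_{z,R}\lesssim\beta\sum_X\varepsilon_Xd_X^{2q}N_X^{1-p}
=\beta M^{1-p}\sum_X\varepsilon_Xd_X^{-5/2}\lesssim\varepsilon\beta M^{1-p}.
\end{equation}

\begin{lem}[Propagation]\label{LR}
Let $\alpha_t$ be the Heisenberg dynamics generated by a sum of on-site self-adjoint operators,
of terms $\Phi_X\in\Alg(X)$ with $|X|\le4$ and $\|\Phi_X\|\lesssim\varepsilon_Xd_X^{1/2}$, and of
one self-adjoint $Y'$ with $\|Y'\|_{z,R}\lesssim1$. Then, uniformly in $R\ge1$,
\[
\|\alpha_t(O)\|_{z,R}\lesssim(1+|t|)^{8q}\|O\|_{z,R}.
\]
\end{lem}
\begin{proof}
Let $\|O\|_{z,R}=1$; all balls are centered at $z$. We estimate the distance from $\alpha_t(O)$
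to $\Alg(\Lambda_r)$. If $r$ is bounded or $|t|>r^{1/8}$, the trivial bound suffices. Otherwise
we make three changes, using Duhamel's formula.

First, replace $O$ and $Y'$ by approximants in $\Alg(\Lambda_{r/4})$, the second self-adjoint.
This costs $C(1+|t|)(1+r/R)^{-q}$.

Second, delete the $\Phi_X$ that meet $\Lambda_r$ and have $\diam X>r^{1/8}$. By \eqref{sum}
their total norm is $\lesssim r^{5/2-(10q-1)/8}\le r^{-q-1}$.

Third, delete all terms not localized in $\Lambda_r$, and call the resulting dynamics
$\alpha'_t$. It keeps $O$ in $\Alg(\Lambda_r)$. The deleted terms that meet $\Lambda_r$ lie
outside $\Lambda_{r/2}$ and have total norm $\lesssim r^{5/2}$. Let $f_X(t)$ be the supremum of
$\|[\alpha'_{\pm t}(O),O']\|$ over $O'$ in the unit ball of $\Alg(X)$. For $X$ disjoint from
$\Lambda_{r/4}$, the Lieb--Robinson inequality \cite{LR,NSY} reads
\[
f_X(t)\le2\sum_{X'\cap X\neq\emptyset}\|\Phi_{X'}\|\int_0^tf_{X'}(s)\,ds .
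\]
On-site terms do not enter it, as one sees in the interaction picture. Starting outside
$\Lambda_{r/2}$, we can iterate $n=\lfloor r^{7/8}/8\rfloor$ times. This gives
$f_X\lesssim(Cr^{1/2}r^{1/8})^n/n!$, which decays faster than any power of $r$.
\end{proof}

\subsection{The energy-lowering identity}
Attach to the site $z$ an empty copy of $\kk_z$. Let $\iota$ be the embedding into the enlarged
Fock space. Let $\Sigma$ be the second quantization of the map exchanging $\kk_z$ with its copy,
and put
\[
T=\Sigma\,\iota\,Q_{z,k},\qquad T^*T=Q_{z,k}.
\]
The operator $T$ empties the site and stores its contents in the copy. We measure an operator
$Z$ into the enlarged space by $\|Z\iota^*\|_{z,R}$.

Let $\tilde{\mathsf H}$ be either $\mathsf H$ or $\mathsf H^\flat$, and put accordingly
\[
W=\sum_{X\ni z}V_X\qquad\text{or}\qquad W=\sum_{X\ni z}V_X^\flat+Y .
\]
Let $H'$ be the on-site term $H_z$ or $H_z^\flat$, acting on the copy. The map $T$ intertwines
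the on-site terms and all couplings that avoid $z$. So for an eigenvector $\Psi\in\LL$ with
eigenvalue $E$,
\[
(\tilde{\mathsf H}+H'-E)\,T\Psi=(WT-TW)\Psi .
\]
The range of $T$ lies in the subspace $\{H'\ge M\}$. There
$\tilde{\mathsf H}+H'-E\ge M-\frac12\ge M/2$, because $\tilde{\mathsf H}\ge E_0$.

Fix $F$ such that $\int F(t)e^{it\omega}dt$ is smooth, vanishes for $\omega\le\frac14$, and
equals $1/\omega$ for $\omega\ge\frac12$. All derivatives of this function are in $L^2$, so
$(1+|t|)^nF\in L^1$ for every $n$. For any bounded $Z\equiv WT-TW$ we obtain
\begin{equation}\label{filter}
Q_{z,k}\equiv\frac1M\int F(t)\,T^*e^{it(\tilde{\mathsf H}+H')/M}\,Z\,
e^{-it\tilde{\mathsf H}/M}\,dt .
\end{equation}
Indeed, both sides agree on each eigenvector in $\LL$.

\subsection{Induction on the range}
\emph{Step 1: $R=\infty$.} Here $[\,\cdot\,]_{z,\infty}$ is the norm of the restriction to
$\LL$. Take $\tilde{\mathsf H}=\mathsf H$. Since $H_y\le M+\pi_M(H_y)$, a unit vector
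$\Psi\in\LL$ satisfies
\[
\|V_XT\Psi\|\le\varepsilon_X\|(1+H_X)Q_{z,k}\Psi\|
\lesssim\varepsilon_X\big(M\|Q_{z,k}\Psi\|+\|\Theta^M_X\Psi\|\big)
\lesssim\varepsilon_X\beta M^{1-p}.
\]
Together with \eqref{source} and \eqref{filter}, this gives
$\beta(\infty)\lesssim\eta+\varepsilon\beta(\infty)$. Hence $\beta(\infty)\lesssim\eta$, and
$\beta(R)\le2^q\beta(\infty)\le C_2\eta$ for $R\ge\diam\Lambda$.

\emph{Step 2: if $\beta(R)\le1$, then $\beta(R)\le C_3\eta$.} Take
$\tilde{\mathsf H}=\mathsf H^\flat$ and
\[
Z=\sum_{X\ni z}V_X^\flat\,\Sigma\iota B_{z,k}-\Sigma\iota B'+YT-TY,
\]
where $B'\equiv\sum_{X\ni z}Q_{z,k}V_X^\flat$ is supplied by \eqref{source}. Then
$Z\equiv WT-TW$. The first sum has norm $\lesssim\varepsilon M\cdot\beta M^{-p}$. With
\eqref{source} and \eqref{Y} we find
\[
\|Z\iota^*\|_{z,R}\lesssim(\eta+\varepsilon\beta)M^{1-p}.
\]
By \eqref{flat2} and \eqref{Y}, Lemma \ref{LR} applies to $(\mathsf H^\flat+H')/M$. The integrand
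in \eqref{filter} is $F(t)\,T^*\alpha_t(Z\iota^*)\,\iota$. Therefore
$[Q_{z,k}]_{z,R}\lesssim(\eta+\varepsilon\beta)M^{-p}$. Taking the supremum over $z$ and $k$
gives $\beta\lesssim\eta+\varepsilon\beta$, which proves the claim for small $\varepsilon$.

\emph{Step 3.} Let $C_4=\max(C_2,C_3)$ and require $2^qC_4\varepsilon\le1$. If
$\beta(2R)\le C_4\eta$, then $\beta(R)\le2^q\beta(2R)\le1$, so $\beta(R)\le C_4\eta$ by Step 2.
Descending through the powers of $2$ from Step 1 gives $\beta(1)\le C_4\eta$. This proves
Proposition \ref{constraints}.\qed

\section{Proof of Proposition \ref{disentangle}}\label{newton}

\subsection{One step of the iteration}
Suppose that $H_z=B_z$ on $\LL'$, where
\begin{equation}\label{hyp}
\|B_z\|\le\delta\le\ell^{-2},\qquad
\dist\big(B_z,\Alg(\Lambda_r(z))\big)\le\vartheta\,r^{-q}\quad(r\ge\ell),
\end{equation}
and $\ell$ is large. We construct a circuit $\mathsf u$ at scale $\ell$, of size
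$\lesssim\ell^2\delta$, and constraints $H_z=B'_z$ on $\mathsf u^*\LL'$. The new constraints obey
the bounds of \eqref{hyp} with
\begin{equation}\label{step}
\ell'=\ell^{3/2},\qquad\delta'\lesssim\ell^6\delta^2+\ell^{2-q}\vartheta,\qquad
\vartheta'\lesssim\ell^2\vartheta .
\end{equation}

\emph{The gates.} Replacing $B_x$ by $Q_xB_x$, we may assume $B_x=Q_xB_x$. Put
$X_x=\Lambda_\ell(x)$. Let $b_x\in\Alg(X_x)$ be the partial expectation of $B_x$ in the vacuum
outside $X_x$. Then $b_x=Q_xb_x$, $\|b_x\|\le\delta$ and $\|B_x-b_x\|\le2\vartheta\ell^{-q}$. Set
\[
s_x=H_{X_x}^{-1}\,b_x\,\Pi_{X_x},\qquad S_x=s_x-s_x^* .
\]
For any set $X$,
\begin{equation}\label{comm}
[H_X,S_x]=H_{X\cap X_x}s_x+(H_{X\cap X_x}s_x)^*,
\end{equation}
which has norm at most $2\delta$. If $X\supset X_x$, the right side is
$b_x\Pi_{X_x}+\Pi_{X_x}b_x^*$, and so
\begin{equation}\label{cancel}
b_x-[H_X,S_x]=(b_x-\Pi_{X_x}b_x^*)\,Q_{X_x}.
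\end{equation}

Divide $\Lambda$ into rectangles with sides comparable to $\ell$, using a single rectangle if
$\ell$ exceeds the size of $\Lambda$. To each rectangle assign the gate $\exp\sum_xS_x$, the sum
running over its sites. The gates fall into boundedly many layers with disjoint supports. Let
$\mathsf u$ be their product.

\emph{The rotated constraints.} Conjugate $H_y=B_y$ by $\mathsf u$, and expand the boundedly many
gates that act on $H_y$ and $b_y$. On $\mathsf u^*\LL'$ we get
\begin{equation}\label{rotated}
H_y=R_y+R'_y+\mathsf u^*(B_y-b_y)\mathsf u,\qquad R_y=b_y-\sum_x[H_y,S_x].
\end{equation}
Here $R_y$ and $R_y'$ are localized within $C\ell$ of $y$, with $\|R_y\|\lesssim\ell^2\delta$ and
$\|R'_y\|\lesssim\ell^4\delta^2$. The term $R_y$ is still of first order. We remove it by
combining neighboring constraints.

\emph{Recombination.} Fix $z$ and let $X=\Lambda_{2\ell}(z)$. The operator $A_z=H_zH_X^{-1}$ is a
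contraction, $A_z=A_zQ_z$, and $H_z=A_z\sum_{y\in X}H_y$. Insert \eqref{rotated} for each $H_y$.
The first-order part is
\[
A_z\sum_{y\in X}R_y=\sum_xA_zr_x,\qquad r_x=\mathbf 1_{x\in X}\,b_x-[H_X,S_x]\in\Alg(X_x).
\]
There are $\lesssim\ell^2$ nonzero terms, and $\|r_x\|\le3\delta$. We distinguish two cases.
\begin{itemize}
\item If $z\in X_x$, then $X_x\subset X$, and $r_x=r_xQ_{X_x}$ by \eqref{cancel}.
\item If $z\notin X_x$, then $r_x$ commutes with $Q_z$, and $A_zr_x=A_zr_xQ_z$.
\end{itemize}
In both cases the term ends in a projection $Q_{X'}=H_{X'}^{-1}\sum_{y\in X'}H_y$, with
$X'=X_x$ or $X'=\{z\}$. Insert \eqref{rotated} there once more.

We have now written $H_z$, on $\mathsf u^*\LL'$, as
\[
B_z'=B''_z+\sum_{|y-z|\le C\ell}O_{zy}\,\mathsf u^*(B_y-b_y)\mathsf u .
\]
The operators $B''_z$ and $O_{zy}$ are localized within $C\ell$ of $z$, and
\[
\|B_z''\|\lesssim\ell^2\cdot\ell^4\delta^2+\ell^2\delta\cdot\ell^2\cdot\ell^2\delta,\qquad
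\sum_y\|O_{zy}\|\lesssim\ell^2+\ell^4\delta\lesssim\ell^2 .
\]
This gives the bound on $\delta'$. For $r\ge\ell^{3/2}$, approximate each $B_y$ in
$\Alg(\Lambda_{r/2}(y))$. This gives the bound on $\vartheta'$, and \eqref{step} is proved.

\subsection{Convergence}
Choose $\ell_0$ large, and then $\eta'$ so small that $\bar\eta=\ell_0^{q/2}\eta'\le1$. We claim
that \eqref{hyp} holds at stage $j$ with
\[
\delta_j=\bar\eta\,\ell_j^{-q/2},\qquad\vartheta_j=\bar\eta\,\ell_j^5 .
\]
This is true for $j=0$. Since $q\ge32$, \eqref{step} gives
$\delta'\lesssim\bar\eta\ell_j^{7-q}\le\bar\eta\ell_j^{-3q/4-1}$ and
$\vartheta'\lesssim\bar\eta\ell_j^7$. For large $\ell_0$ these are at most $\delta_{j+1}$ and
$\vartheta_{j+1}$.

The circuits therefore have the stated sizes. As $\Lambda$ is finite,
$U_j=\mathsf u_0\cdots\mathsf u_{j-1}$ converges in norm. For $\Psi\in\LL'$ we have
$\|Q_zU_j^*\Psi\|\le\|H_zU_j^*\Psi\|\le\delta_j\|\Psi\|\to0$. Hence $U^*\Psi\in\Ran\Pi$.\qed

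\section{Proofs of topological equivalence}\label{topproof}

\begin{proof}[Proof of Theorem \ref{main}(d)]
Fix $\lambda$ and $L$; no uniform modulus of continuity is needed. In Appendix \ref{lifting} the
spaces $\kk_z$ and the projections $\Pi_X$ do not depend on $\theta$. The operators $I$,
$H_X^{-1}$, $H_yH_X^{-1}$ for $y\in X$, and $V_X(1+H_X)^{-1}$ are norm continuous in $\theta$.

We first choose the constraints continuously. Given $\theta_0$, take $B_z(\theta_0)$ from
Proposition \ref{constraints}. Pick a number in
$(E_0(\theta_0)+\frac13,E_0(\theta_0)+\frac12)$ that is not an eigenvalue of
$\mathsf H(\theta_0)$, and let $\mathsf e(\theta)$ be the spectral projection of
$\mathsf H(\theta)$ below it. Near $\theta_0$ this finite-rank projection is continuous, and by
elliptic regularity so is $H_z(\theta)\mathsf e(\theta)$. Put
\[
B_z(\theta)=B_z(\theta_0)+\big(H_z(\theta)-B_z(\theta_0)\big)\mathsf e(\theta).
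\]
The correction vanishes at $\theta_0$. So near $\theta_0$ we have
$\|B_z(\theta)\|_{z,1}\lesssim\eta$, and $B_z(\theta)=H_z(\theta)$ on
$\LL'(\theta)=\Ran\mathbf 1(\mathsf H(\theta)\le E_0(\theta)+\frac14)$. Both conditions are convex
in $B_z$. A partition of unity therefore gives continuous $B_z(\theta)$ on the whole torus.

Apply Proposition \ref{disentangle} to $\LL'(\theta)$. Each step in Section \ref{newton} is given
by formulas continuous in the data, and the convergence is uniform in $\theta$. Thus $U(\theta)$
and $H_\Lambda U(\theta)\Pi$ are continuous, and so are the operators \eqref{defs}. The proofs of
(a)--(c) apply with $\LL'$ in place of $\LL$, and $\LL'$ corresponds to the window $\gamma/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{topology}]
(a) By Theorem \ref{main}(a), the two Hamiltonians have the same eigenvalues up to
$\mathcal E_1+\gamma/8$. The continuous map $\JJ(\theta)$ restricts to a unitary between the
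spans of their first $d$ eigenvectors. It is a bundle isomorphism, so the Chern numbers agree.

(b) Take $\nu$ from the definition of a stable gap, and put
$\Phi(\theta)=|\rho^\lambda|^{-1}H^\eff(\theta)-H^\TB(\theta)$. By Theorem \ref{hubbard},
$\|\Phi(\theta)\|_\nu\le\varepsilon_1$ for large $\lambda$. The gap above the $d$-th eigenvalue of
$H^\TB(\theta)+s\Phi(\theta)$ is then at least $\Delta$ for all $s\in[0,1]$ and all $\theta$.
Hence $H^\TB$ and $H^\eff$ have the same Chern number. Since
$(1+\Delta)|\rho^\lambda|<\gamma/8$ for large $\lambda$, Theorem \ref{main}(a) and part (a)
transfer the gap and the Chern number to $H$.
\end{proof}

\appendix

\section{Decomposition into cells; proof of Proposition \ref{lift}}\label{lifting}

We localize with a quadratic partition of unity and second quantize the resulting isometry, a
device familiar from \cite{DG}. Spin is suppressed. Exponents $C$ depend on the fixed data and
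on the indices $s,m$ below, but not on the cell size, $\tau$ or $L$.

\paragraph{Step 1: tame operators.}
Let $\mathcal H^s$ be the Sobolev spaces defined by the magnetic derivatives. Let $(\phi_y)$ be a
smooth partition of unity at unit scale. Call an operator $T$ \emph{tame of order $j$} if, for all
integers $s,m\ge0$,
\[
\|\phi_yT\phi_{y'}\|_{\mathcal H^{s+j}\to\mathcal H^s}\le\lambda^C(1+|y-y'|)^{-m}.
\]
Products of tame operators are tame, and their orders add.

Let $t_{nn'}=\langle u_n,hu_{n'}\rangle$. By (h2), $h^su_n=\sum_{n'}(t^s)_{n'n}u_{n'}$. So (h3)
gives $\|e^{|x-n|/2\lambda^3}h^su_n\|\le\lambda^C$. By (h1) and elliptic regularity in a local
gauge, all magnetic derivatives of $u_n$ obey the same bound. Thus $P$ is tame and smoothing,
and $P^\perp=1-P$ is tame of order $0$.

Suppose that $\zeta$ is smooth and all its derivatives of positive order are $O(D^{-1})$. Then
$D[h,\zeta]$ is tame of order $1$. Also $D[P,\zeta]$ is tame of order $0$, as its kernel
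$D\,P(x,x')(\zeta(x')-\zeta(x))$ shows.

\paragraph{Step 2: the on-site operators.}
Divide $\TT_L$ into square cells of side $D$, where $1\le D\le L/10$ is chosen below. Let
$\square_z\subset\RR^2$ be a square of side $6D$ concentric with a fixed lift of the cell $z$.
Choose real smooth cutoffs, varying on the scale $D$, such that
\[
\sum_z\zeta_z^2=1,\qquad\chi_z=1\text{ near }\supp\zeta_z,\qquad
\supp\chi_z\subset\tfrac23\square_z,\qquad\chi_z^2+\bar\chi_z^2=1 .
\]
Put $\kk'_z=L^2(\square_z)$. Then $Ju=(\zeta_zu)_z$ is an isometry into $\bigoplus_z\kk_z'$, and
so is
\[
Iu=\big(\langle u_n,u\rangle\big)_{n\in\GG}\oplus JP^\perp u
\]
into $\bigoplus_z\kk_z$. On $\kk'_z$, with Dirichlet conditions, define
\[
k_z=h+\gamma\big(\chi_zP\chi_z+\bar\chi_z^2\big),\qquad k=\bigoplus_zk_z,\qquad
H_z=\tfrac2\gamma\,\dG(0\oplus k_z).
\]
We have $h+\gamma P\ge\gamma-\lambda^C\tau$ and
\[
\chi_zP\chi_z+\bar\chi_z^2\ge\chi_zP\chi_z+\bar\chi_zP\bar\chi_z\ge P-\lambda^C/D .
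\]
Hence $k_z\ge\gamma/2$ when $D$ is large and $\tau$ is small. So $H_z$ has the required spectrum,
and $\Ran\Pi=\F_\GG$.

For integers $s\ge0$,
\begin{equation}\label{sobolev}
\|k_z^{s/2}u\|\le\lambda^C\|u\|_{\mathcal H^s}\ \text{ if }\supp u\subset\supp\chi_z,\qquad
\|\chi_zu\|_{\mathcal H^s}\le\lambda^C\|k_z^{s/2}u\| .
\end{equation}
The first bound holds because $k_z$ preserves the support condition. The second is interior
elliptic regularity, using that $P$ is smoothing.

From $k_z\ge\gamma/2$ and (h1) we get $k_z\gtrsim\lambda^{-2}(-i\nabla-\lambda Ax)^2$. The
diamagnetic bound on the heat trace then shows that the $j$-th eigenvalue of $k_z$ is
$\gtrsim j\lambda^{-2}D^{-2}$. A cell contains $\lesssim D^2$ atoms. By the Pauli principle, the
particle number $\mathcal N_z$ of $\F(\kk_z)$ therefore satisfies
\begin{equation}\label{pauli}
\mathcal N_z^2\lesssim\lambda^2D^4(1+H_z).
\end{equation}

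\paragraph{Step 3: the one-body terms.}
Let $\mathsf p=JP^\perp J^*$. This projection preserves the form domain of $k$, and
$(I\hh)^\perp=\Ran\mathsf p^\perp$. Define
\[
\hat h=IhI^*+\mathsf p^\perp k\mathsf p^\perp,\qquad\hat w=(I\otimes I)\,w\,(I\otimes I)^*,\qquad
\tfrac\gamma2\,\mathsf H=\dG(\hat h-\mu)+g\sum_{i<j}\hat w_{ij}.
\]
Then \eqref{decouple} holds with $h_{\rm aux}=\mathsf p^\perp k\mathsf p^\perp-\mu$.

The operator $\mathcal R=kJP^\perp-JP^\perp h$ has components
\[
\mathcal R_z=\big([h,\zeta_z]+\gamma\chi_z[P,\zeta_z]\big)P^\perp .
\]
Expanding $\mathsf p^\perp k\mathsf p^\perp$ gives
\[
\hat h=t\oplus\big(k-\mathsf p^\perp\mathcal RJ^*-J\mathcal R^*\big).
\]
Let $T$ be the $(z,z')$ block of $\mathsf p^\perp\mathcal RJ^*+J\mathcal R^*$. Step 1, the Schur
test and \eqref{sobolev} give
\[
\|k_z^s\,T\,k_{z'}^{-s-1/2}\|\le b:=\lambda^CD^{-1}(1+|z-z'|)^{-m}\qquad(s=0,p).
\]
Let $X=\{z,z'\}$, and consider states with $N$ particles in $\kk'_X$. The energy of the other
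particles commutes with $T_i$, the copy of $T$ acting on particle $i$. Hence
\[
\|(1+H_X)^sT_i\psi\|\lesssim b\,\|k_i^{1/2}(1+H_X)^s\psi\| .
\]
Sum over $i$, and use Cauchy--Schwarz and $N\le H_X$. This gives
\[
\|(1+H_X)^s\dG(T)(1+H_X)^{-s-1}\|\lesssim b .
\]
These terms annihilate $\Ran\Pi_X$. They contribute at most $\lambda^C/D$ to $\varepsilon$ and
\emph{nothing} to $\eta$. We now fix $D$, comparable to a power of $\lambda$, so that this
contribution is at most $\varepsilon_0/2$.

\paragraph{Step 4: the remaining terms.}
These are $\dG(t)$, the chemical potential and the interaction. Multiplication by $w(x-x')$ has
finite range and is bounded on $\mathcal H^{2s}\otimes L^2$ and on $L^2\otimes\mathcal H^{2s}$.
Consider the block of $\hat w$ with cell indices $z_1,\dots,z_4$, and let $X$ be the set of these
indices. By Step 1 and \eqref{sobolev}, the block is bounded on $\Dom(1+k_1+k_2)^s$ with norm at
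most $\lambda^C(1+\diam X)^{-m}$. Here $k$ is extended by zero to $\ell^2(\GG)$.

Summing over pairs of particles costs a factor $\mathcal N_X^2$, which \eqref{pauli} bounds by
$\lambda^C(1+H_X)$. The other two terms are treated in the same way, using (h3). Group the blocks
by their sets $X$ to obtain symmetric operators. Their total contribution to both $\varepsilon$
and $\eta$ is at most $\lambda^C\tau$. This proves \eqref{V} and \eqref{sum} for large $\kappa$.

Finally, $H_\Lambda$ has compact resolvent, and hence so does $\mathsf H$. By \eqref{decouple},
$\LL$ is spanned by the images of finitely many eigenfunctions of $H$ with definite particle
number. These are smooth, so $\LL\subset\Dom H_\Lambda^p$ by \eqref{sobolev}. The twist $\theta$
enters only through the boundary phases in $J$ and through the $u_n$. If the $u_n$ are
continuous in $L^2$, then by Step 1 they are continuous in every local Sobolev norm. This gives
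the continuity used in Section \ref{topproof}.\qed

\section{The limiting model; proof of Theorem \ref{hubbard}}\label{limit}

We first work on the plane. Let $\varphi_n$ be the magnetic translate of $\varphi_0$ to
$n\in(a\ZZ)^2$, and let $P_{\rm orb}$ project onto their span. Let $J_{\rm orb}$ be the partial
isometry sending the symmetrically orthonormalized $\varphi_n$ to the standard basis of
$\ell^2((a\ZZ)^2)$. Write $\rho=\rho^\lambda$. We use the following results of \cite{SW}
(Sections 2--5 of the arXiv version), which rest on \cite{FSW}.
\begin{enumerate}
\item[(i)] $\|(\rho^{-1}h-\xi)^{-1}-J_{\rm orb}^*(h^\TB-\xi)^{-1}J_{\rm orb}\|
\lesssim e^{-c\lambda}$ for $\xi$ in compact subsets of the resolvent set of $h^\TB$.
\item[(ii)] The form of $h$ is at least $c>0$ on $\Ran P_{\rm orb}^\perp$, and
$\|hP_{\rm orb}\|\to0$.
\item[(iii)] $|\varphi_0(x)|\lesssim\sqrt\lambda\,e^{-\lambda(|x|^2-r_0^2)/4}$ for $|x|\ge r_0$,
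where $r_0$ is the radius of $\supp v_0$. The Gram matrix of the $\varphi_n$ is
$1+O(e^{-c\lambda})$, and $e^{-C\lambda}\le|\rho|\le e^{-c\lambda}$.
\end{enumerate}

Let $P=\mathbf 1(|h|\le5|\rho|)$. Contour integration of (i) gives
\begin{equation}\label{riesz}
\|P-P_{\rm orb}\|+\|\rho^{-1}hP-J_{\rm orb}^*h^\TB J_{\rm orb}\|\lesssim e^{-c\lambda}.
\end{equation}
Let $\gamma$ be half the constant in (ii). By (ii), $\mathbf 1(h<\gamma)$ is also close to
$P_{\rm orb}$. It dominates $P$, so it equals $P$.

On the circle $|\xi|=\gamma/2$ we have
$\|(-i\nabla-\lambda Ax)(h-\xi)^{-1}\|\lesssim\lambda$. The Combes--Thomas argument therefore
shows that $P$ is uniformly bounded on $L^2$ with the weights $e^{c|x-n|/\lambda}$. Let
$\mathsf G_{nm}=\langle\varphi_n,P\varphi_m\rangle$. By (iii) and \eqref{riesz},
\[
|\mathsf G_{nm}-\delta_{nm}|\lesssim\min\big(e^{-c\lambda},e^{-c|n-m|/\lambda}\big).
\]
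Thus $\mathsf G-1$ is exponentially small in a Schur norm with weight $e^{c'|n-m|/\lambda}$, and
the power series for $\mathsf G^{-1/2}$ converges in that norm. The functions
$u_n=\sum_m(\mathsf G^{-1/2})_{mn}P\varphi_m$ form an orthonormal basis of $\Ran P$. They transform
like the $\varphi_n$ under magnetic translations, and
\[
\|u_n-\varphi_n\|\lesssim e^{-c\lambda},\qquad\|e^{c|x-n|/\lambda}u_n\|\lesssim1,
\]
after decreasing $c$. By \eqref{riesz}, and by Combes--Thomas applied to $hP$, the hoppings
$t_{nm}=\langle u_n,hu_m\rangle$ satisfy
\[
|\rho^{-1}t_{nm}-h^\TB_{nm}|\lesssim e^{-c\lambda},\qquad|t_{nm}|\lesssim e^{-c|n-m|/\lambda}.
\]
Use the first bound for $|n-m|\le\lambda^3$. For larger distances use the second, together with
$|\rho|\ge e^{-C\lambda}$. The result is
\begin{equation}\label{hop}
|\rho^{-1}t_{nm}-h^\TB_{nm}|\lesssim e^{-c\lambda}e^{-2|n-m|/\lambda^3}.
\end{equation}

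Now take the Bloch--Floquet transform with respect to the commuting magnetic translations by
$Le_1$ and $Le_2$. The twisted periodizations of $u_n$, $n\in[0,L)^2$, are continuous in $\theta$
and form an orthonormal basis of the low band on the torus. The hopping matrix is the
periodization of $t$. So Assumption \ref{band} holds for every $\theta$ with $\tau=C|\rho|$, and
Theorem \ref{main} gives
\[
\|H^\eff-H^P\|_\nu\lesssim\lambda^\kappa\rho^2=o(|\rho|).
\]

It remains to compare $|\rho|^{-1}H^P$ with $H^\TB$. The hopping terms converge by \eqref{hop}.
By (iii), $\int|\varphi_n||\varphi_{n'}|\lesssim e^{-c\lambda}$ for $n\ne n'$. Hence
\[
\langle u_n\otimes u_m,\,w\,u_{n'}\otimes u_{m'}\rangle
=\delta_{nn'}\delta_{mm'}\big(|\varphi_0|^2*w*|\varphi_0|^2\big)(n-m)+O(e^{-c\lambda}).
\]
These matrix elements are also $\lesssim e^{-cr/\lambda}$, where $r$ is the diameter of
$\{n,m,n',m'\}$. So the errors tend to zero in $\|\cdot\|_\nu$.

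Finally, $\int v_0|\varphi_0|^2\le\lambda^{-2}e_0^\lambda\to\min v_0$. Since the minimum is
unique, $|\varphi_0|^2$ converges to the point mass at the origin, and by (iii) it has Gaussian
tails. The convolution therefore converges to $w$ in every polynomially weighted sup-norm. All
these bounds are uniform in $L\ge\lambda^\kappa$ and $\theta$.\qed

\end{document}
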